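\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\ep}{\varepsilon}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathfrak X}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\sgn}{sgn}

\title{On hereditary coarse universality of separable dual Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
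We construct a separable dual Banach space all of whose infinite-dimensional subspaces are coarsely and uniformly universal for separable metric spaces. Every such subspace $Y$ is uniformly homeomorphic to $Y\oplus c_0$, and $c_0$ embeds into $Y$ by a uniform embedding whose coarse Lipschitz distortion is arbitrarily close to the optimal value $2$. We also give a second hereditarily universal example, whose lower block estimates are arbitrarily close to those of $\ell_1$ and whose predual has Szlenk index $\omega$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Banach space is \emph{coarsely universal} if every separable metric space coarsely embeds into it. By Aharoni's theorem \cite{A} it is enough to embed $c_0$. A separable dual space contains neither a linear nor a bi-Lipschitz copy of $c_0$, and this paper is concerned with how much of this obstruction survives in the coarse category. Throughout, a \emph{subspace} is closed and infinite-dimensional.

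Kalton \cite{K2} proved that reflexive spaces are not coarsely universal. Braga, Lancien, Petitjean and Proch\'azka \cite{BLPP} asked whether the same is true of separable duals. Jackson, Krause and Sar\i{} \cite{JKS} confirmed this for several classes, including spaces with an asymptotically unconditional boundedly complete basis, duals with a conditional spreading basis, and many James tree spaces. The general question was recently settled by Sar\i{} \cite{Sa}, who showed that $c_0$ has a coarse Lipschitz embedding into a separable dual, and that the infimum of the possible distortions is $2$.

In Sar\i's example universality disappears on passing to a suitable subspace. The space is an $\ell_1$-sum of isomorphic copies of $\ell_1$, so each of its subspaces contains $\ell_1$, which coarsely embeds into Hilbert space. The universal H\"older-free spaces of \cite{K1,FC} are $\ell_1$-saturated as well. This leaves room for a weaker form of the obstruction: perhaps every separable dual has at least one subspace which is not coarsely universal. More generally, one might expect that a space whose subspaces all contain $c_0$ coarsely must contain $c_0$ linearly.

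We show that even these statements fail. \emph{There is a separable dual Banach space such that every separable metric space embeds, coarse Lipschitz and uniformly, into every one of its subspaces} (Theorem \ref{main} and Corollary \ref{cor}). More precisely, for each subspace $Y$ and each $\ep>0$ there is a quotient map from $Y$ onto $c_0$ with a uniformly continuous right inverse $F$ satisfying
\[
\|x-y\|\le\|F(x)-F(y)\|\le(2+\ep)\|x-y\|\qquad\text{whenever }\|x-y\|\ge\ep .
\]
By the lower bound in \cite{Sa} the constant $2$ is optimal. It follows that \emph{every subspace $Y$ is uniformly homeomorphic to $Y\oplus c_0$}. The space may be taken hereditarily indecomposable.

A variant of the construction shows that the known asymptotic obstructions are sharp. \emph{For any $\kappa:\N\to[16,\infty)$ tending to infinity there is a space with a boundedly complete basis, all of whose subspaces are coarsely and uniformly universal, in which all block sequences satisfy}
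\[
\Big\|\sum_{i=1}^kx_i\Big\|\ge\frac1{\kappa(k)}\sum_{i=1}^k\|x_i\|
\]
(Theorem \ref{main2}). So asymptotic unconditionality in the theorem of \cite{JKS} cannot be relaxed to any unbounded growth of the unconditionality constants. The predual of this space has Szlenk index $\omega$. By contrast, it is shown in \cite{BLPP} that the dual of a space with Szlenk index $\omega$ has no coarse Lipschitz copy of $c_0$, and that the dual of a space with summable Szlenk index has no coarse copy.

The proof has a nonlinear part and a linear part. In Section \ref{sec:lift} we embed $c_0$ into any space that has a quotient map onto $c_0$ with suitable finite-dimensional liftings. A vector of $c_0$ is cut into its level sets, and each level is lifted at a place determined by the end of its support. For nearby vectors these places nearly interlace. The decomposition into levels is the one behind Sar\i's parent map \cite{Sa}, and the use of uniformly continuous sections follows Kalton \cite{K1}.

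The main work is to find such liftings in every subspace of a space without $c_0$. A space of this kind can contain neither $\ell_1$ nor a reflexive subspace, and our examples are relatives of Gowers' tree space \cite{G1} (see also \cite{AAT,AM2}). We use Maurey--Rosenthal coding \cite{MR}, rapidly increasing sequences and exact pairs \cite{Sch,GM,AAT}, and Gowers' $\ell_2$-sums of special functionals. For the first example we also use saturation under constraints, introduced by Odell and Schlumprecht \cite{OS} and developed by Argyros and Motakis \cite{AM1}. Two features are adapted to the present problem. Each edge of the coding tree records a whole list of functionals, so that a single branch defines an operator onto $c_0$. Also, the $\ell_2$-sums are taken only over incomparable segments, so that they cannot combine different coordinates of this operator. The spaces are defined in Section \ref{sec:spaces}, and all the estimates we need are proved in Sections \ref{sec:exact} and \ref{sec:main}.

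\section{Preliminaries}

\subsection{Coarse and uniform embeddings}
Let $f$ be a map between metric spaces such that
\[
\rho(d(x,y))\le d(f(x),f(y))\le\omega(d(x,y))
\]
for some nondecreasing $\rho,\omega:[0,\infty)\to[0,\infty)$. It is a \emph{coarse embedding} if $\rho(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if $\rho(t)>0$ for $t>0$ and $\omega(t)\to0$ as $t\to0$. It is a \emph{coarse Lipschitz embedding} with distortion at most $D$ if $\rho(t)=at$ and $\omega(t)=aDt$ for some $a>0$ and all large $t$. Aharoni's theorem \cite{A} states that every separable metric space has a bi-Lipschitz embedding into $c_0$.

\subsection{Block sequences}
Scalars are real, and we refer to \cite{LT} for the standard facts on bases. We identify $\ell_\infty^d$ with the span of the first $d$ unit vectors of $c_0$. For $x\in c_{00}$ and an interval $E\subseteq\N$, the restriction of $x$ to $E$ is $Ex$. The smallest interval containing $\supp x$ is $\ran x$. Given a sequence $(x_i)$, we write $x_I=\sum_{i\in I}x_i$.

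In a space with a bimonotone basis put
\[
|x|_n=\sup\Big\{\sum_{r=1}^n\|E_rx\|:\ E_1<\dots<E_n\text{ intervals}\Big\}.
\]
For a function $g:\{0,1,2,\dots\}\to[0,\infty)$ put
\[
\gamma(g)=\limsup_{N\to\infty}\frac{g(N)}N,\qquad
g^{[n]}(N)=\max\Big\{\sum_{r=1}^ng(N_r):\sum_{r=1}^nN_r\le N+n\Big\}.
\]

\begin{fact}\label{count}
Suppose $x_1,\dots,x_N$ are supported in successive intervals and $\|x_I\|\le g(|I|)$ for all intervals $I\subseteq[1,N]$. Then $|x_1+\dots+x_N|_n\le g^{[n]}(N)$. Moreover, $\gamma(g^{[n]})\le\gamma(g)$ for every $n$.
\end{fact}

Indeed, if $E_r$ meets $N_r$ of the $N$ supporting intervals, then $\sum_rN_r\le N+n$. For the second assertion, note that for each $\gamma'>\gamma(g)$ there is $B$ with $g(N)\le\gamma'N+B$ for all $N$.

\section{Embedding $c_0$ by asymptotic liftings}\label{sec:lift}

For a finitely supported sequence $(u_i)$ of vectors in $c_0$ let
\[
\Sigma(u_i)=\max\{\|u_I\|: I\text{ an interval}\}.
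\]
For scalars this is the bimonotone norm of the summing basis.

\begin{definition}
A \emph{lifting system} in a Banach space $Y$ consists of an operator $Q:Y\to c_0$ with $\|Q\|\le1$ and uniformly bounded operators $S_d:\ell_\infty^d\to Y$, $d\in\N$, such that $QS_du=u$ for all $u\in\ell_\infty^d$. Its \emph{growth function} is
\[
\Lambda(k)=\lim_{d\to\infty}\sup\Big\{\Big\|\sum_{i=1}^kS_{d_i}u_i\Big\|:\ d\le d_1<\dots<d_k,\ u_i\in\ell_\infty^{d_i},\ \Sigma(u_i)\le1\Big\}.
\]
\end{definition}

The function $\Lambda$ is nondecreasing, and $\Lambda(k)\le k\sup_d\|S_d\|$.

\begin{theorem}\label{embed}
Let $Q,(S_d)$ be a lifting system in $Y$.

(i) Suppose $\Lambda(k)\le\beta$ for all $k$. Then for every $\ep>0$ there is a uniformly continuous $F:c_0\to Y$ such that $QF(x)=x$ for all $x$, and $\|F(x)-F(y)\|\le(2\beta+\ep)\|x-y\|$ whenever $\|x-y\|\ge\ep$.

(ii) Suppose $\Lambda(k)/k\to0$. Then there is a map from $c_0$ into $Y$ which is both a coarse and a uniform embedding.
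\end{theorem}

\begin{proof}
Let $B=\sup_d\|S_d\|$, fix $0<\eta<1$, and put $K_n=\lceil2^{n+3}/\eta\rceil$. Choose a subsequence $(U_n)$ of $(S_d)$ such that
\begin{equation}\label{sub}
\Big\|\sum_{m\ge n}U_mu_m\Big\|\le(\Lambda(K_n)+\eta)\,\Sigma(u_m)
\end{equation}
whenever $u_m\in\ell_\infty^m$ and at most $K_n$ of the $u_m$ are nonzero.

For $x\in c_0$ let
\[
\tau_n(x)=\max\Big\{\sup_{j\ge n}|x_j|,\ (1+\eta)\|x\|-\eta n\Big\}.
\]
Each $\tau_n$ is $(1+\eta)$-Lipschitz, and $\tau_n(x)$ decreases to $0$. Also $\tau_n(x)\ge\|x\|$ if $n\le\max\{1,\|x\|\}$. For $0<a<\|x\|$ put
\[
n(x,a)=\max\{n:\tau_n(x)>a\},\qquad s_a(x)=\sum_{|x_j|>a}\sgn(x_j)e_j .
\]
Then $s_a(x)\in\ell_\infty^{n(x,a)}$, and we may define
\[
F(x)=\int_0^{\|x\|}U_{n(x,a)}s_a(x)\,da .
\]
The integrand is a step function with countably many values, each of norm at most $B$. Clearly $F(0)=0$ and $QF(x)=x$.

Let $\delta=\|x-y\|>0$. Let $q\ge0$ be the least integer with $2^{-q}\le\delta$, and let $n_0$ be the integer part of $\max\{1,\min(\|x\|,\|y\|)\}$. We claim that
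\begin{equation}\label{modulus}
\|F(x)-F(y)\|\le2(1+3\eta)\big(\Lambda(K_{n_0+q})+\eta+Bq\big)\delta .
\end{equation}

Put $h=\eta\delta$. Then $F$ is the average over $0<\omega<h$ of the maps
\[
F_\omega(x)=h\sum_{\substack{a\in\omega+h\Z\\0<a<\|x\|}}U_{n(x,a)}s_a(x)=\sum_nU_nw_n(x),
\]
where $w_n(x)$ is the sum of those $hs_a(x)$ for which $n(x,a)=n$. The $j$th coordinate of $\sum_{m\ge n}w_m(x)$ is within $h$ of $\sgn(x_j)\min\{|x_j|,\tau_n(x)\}$. This last number is the median of $-\tau_n(x)$, $x_j$ and $\tau_n(x)$, so it is a $(1+\eta)$-Lipschitz function of $x$. Hence every tail sum of the sequence $u_n=w_n(x)-w_n(y)$ has norm at most $(1+3\eta)\delta$, and
\[
\Sigma(u_n)\le2(1+3\eta)\delta .
\]

We have $u_n=0$ for $n<n_0$. Since $\|x\|,\|y\|\le2n_0+\delta$, the number of nonzero $u_n$ is at most
\[
2\Big(\frac{2n_0+\delta}h+1\Big)\le\frac{8n_02^q}\eta\le K_{n_0+q}.
\]
Apply \eqref{sub} to the terms with $n\ge n_0+q$, and the triangle inequality to the remaining $q$ terms. This gives \eqref{modulus} for each $F_\omega$, and hence for $F$.

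(i) If $\Lambda\le\beta$, then \eqref{modulus} shows that $F$ is uniformly continuous. For small $\eta$ it gives the required estimate when $\delta\ge1$, since then $q=0$. Now replace $F$ by $x\mapsto\ep F(x/\ep)$.

(ii) On the unit ball $n_0=1$ and $\delta\le2^{1-q}$. As $\Lambda(K_{1+q})=o(2^q)$, the map $F$ is bounded and uniformly continuous on the ball. Let $\omega_F$ be its modulus of continuity there. Aharoni's theorem, applied to the truncated metric of $c_0$, gives $c>0$ and $\iota:c_0\to c_0$ with $\iota(0)=0$ and
\[
c\min\{1,\|x-y\|\}\le\|\iota(x)-\iota(y)\|\le\min\{1,\|x-y\|\}.
\]
Let $J_n:c_0\to c_0$ be linear isometries with disjointly supported ranges. Choose $r_n>0$ with $\omega_F(n/r_n)\le4^{-n}$, and put
\[
G(x)=\sum_n2^nF\big(J_n\iota(x/r_n)\big).
\]
The $n$th term is bounded, uniformly continuous and zero at $0$. Its values at $x$ and $y$ differ by at most $2^{-n}$ if $\|x-y\|\le n$. So $G$ is well defined and uniformly continuous, with a finite modulus. Applying $Q$ gives
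\[
\|G(x)-G(y)\|\ge c\sup_n2^n\min\{1,\|x-y\|/r_n\},
\]
which is positive for $x\ne y$ and tends to infinity with $\|x-y\|$.
\end{proof}

\section{Two spaces of Gowers tree type}\label{sec:spaces}

We define two spaces $\X_0$ and $\X_1$ at the same time. Unless one of them is specified, each statement below applies to both.

Let $m_1=16$, $m_{t+1}=m_t^2$ and $n_0=2$, and fix any integers $n_t\ge(3n_{t-1})^{m_t}$, $t\in\N$. We will often use the estimates
\[
\sum_t\frac1{m_t}\le\frac1{15},\qquad\sum_{t\ge s}\frac1{m_t}\le\frac2{m_s}.
\]

\subsection{The coding tree}
A \emph{list} is an eventually zero sequence $\xi=(\xi_j)_{j\in\N}$ of vectors in $c_{00}$ with rational coordinates. There are countably many lists. We may therefore assign to each integer $t\ge2$ a \emph{parent} $t^-\in\{1,\dots,t-1\}$ and a list $\xi^t$ so that every pair consisting of a positive integer and a list occurs as $(t^-,\xi^t)$ for some $t$. This makes $\N$ a tree with root $1$. Inequality signs and intervals always refer to the usual order of $\N$, and comparability to the tree order.

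A \emph{segment} is a nonempty set $\Gamma=\{t_1<\dots<t_k\}$ with $t_{l+1}^-=t_l$ for $l<k$. A \emph{path} is a segment starting at the root, and a \emph{branch} is an infinite sequence of the same kind. Two segments are \emph{incomparable} if no node of one is comparable with a node of the other. This holds exactly when their first nodes are incomparable.

\subsection{The norms}
We define sets $W$, $W_t$ and $D_p$ ($t,p\in\N$) of finitely supported functionals. The members of $W_t$ are said to have \emph{weight} $t$. A \emph{special functional} along the segment $\Gamma=\{t_1<\dots<t_k\}$ is a functional
\[
\Phi=\pm E(\phi_1+\dots+\phi_k),
\]
where $E$ is an interval, $\phi_l\in W_{t_l}$ for $l\le k$, and there is $j\in\N$ such that $\phi_l=\xi_j^{t_{l+1}}$ for all $l<k$. Thus $\Gamma$ and $j$ determine every $\phi_l$ except the last. A \emph{combination} is a finite sum
\[
\psi=\sum_\nu\lambda_\nu\Phi_\nu,\qquad\lambda_\nu\in\mathbb Q,\quad\sum_\nu\lambda_\nu^2\le1,
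\]
of special functionals along pairwise incomparable segments.

Let $W$, $W_t$, $D_p$ be the smallest sets with the following properties.
\begin{enumerate}
\item $W$ contains $0$, all $\pm e_i^*$ and all combinations.
\item $W_t$ contains $m_t^{-1}(\alpha_1+\dots+\alpha_{n_t})$ whenever $p_1<\dots<p_{n_t+1}$ and each $\alpha_r\in D_{p_r}$ is supported in $[p_r,p_{r+1})$.
\item For $\X_1$, $D_p=W$ for all $p$. For $\X_0$, $D_p$ consists of the combinations with $\max_\nu|\lambda_\nu|\le1/p$, and of the averages $q^{-1}(f_1+\dots+f_q)$, where $q\ge p$ and the $f_i\in W$ are supported in successive intervals.
\end{enumerate}
By induction, these sets are symmetric and closed under restriction to intervals. Their members have rational coordinates, bounded by $1/m_t$ for $W_t$ and by $1$ for $W$ and $D_p$. For the last bound, note that a combination uses each weight at most once.

For $x\in c_{00}$ put
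\[
\|x\|=\sup_{f\in W}f(x),\qquad\|x\|_t=\sup_{\phi\in W_t}\phi(x),\qquad\av{x}_p=\sup_{\alpha\in D_p}\alpha(x).
\]
The space is the completion of $(c_{00},\|\cdot\|)$, and $(e_i)$ is a normalized bimonotone basis for it. Both $\|x\|_t$ and $\av x_p$ are at most $\|x\|$, and $\av x_p$ decreases with $p$. Also $\|x\|_t\le\|x\|_{\ell_1}/m_t$. On $\X_0$ we will eventually use the equivalent bimonotone norm
\[
\tn x=\max\Big\{\tfrac12\|x\|,\ \sup_{\Phi\text{ special}}\Phi(x)\Big\}.
\]

A combination is always considered together with a representation. If $V$ is an interval, $\psi^V$ denotes the sum of the terms of $\psi$ whose weights lie in $V$. It is again a combination, and it is special or zero if $\psi$ is special. In particular $|\psi^{\{t\}}(x)|\le\|x\|_t$. We write $\psi^{>T}$ for $\psi^{(T,\infty)}$.

The definitions give the following estimates. For successive vectors $x_i$,
\begin{equation}\label{lower1}
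\av{x_1+\dots+x_p}_p\ge\frac1p\sum_{i=1}^p\|x_i\|.
\end{equation}
If $k\le n_t$ and $\supp x_i\subseteq[p_i,p_{i+1})$, where $p_1<\dots<p_{k+1}$, then
\begin{equation}\label{lower2}
m_t\|x_1+\dots+x_k\|_t\ge\sum_{i=1}^k\av{x_i}_{p_i}.
\end{equation}
In the other direction,
\begin{gather}
m_t\|x\|_t\le|x|_{n_t},\label{upper1}\\
m_t\|x\|_t\le\|x\|+n_t\av x_p\qquad\text{if }p\le\min\supp x.\label{upper2}
\end{gather}
For \eqref{upper2}, observe that among the intervals $[p_r,p_{r+1})$ meeting $\supp x$, all but the first have $p_r\ge p$.

\begin{lemma}\label{bc}
The basis $(e_i)$ is boundedly complete. Hence $\X_1$ and $(\X_0,\tn\cdot)$ are isometric to separable dual spaces.
\end{lemma}

\begin{proof}
Otherwise there is a block sequence $(x_i)$ with $\|x_i\|\ge1$ and bounded partial sums. Group it into consecutive sums $v_1<v_2<\cdots$, where $v_r$ has $p_r=\min\supp v_r$ terms. By \eqref{lower1} and \eqref{lower2}, $\|v_1+\dots+v_{n_t}\|\ge n_t/m_t$, which is unbounded. Finally, a space with a monotone boundedly complete basis is isometric to the dual of the span of its biorthogonal functionals.
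\end{proof}

\section{Exact pairs in block subspaces}\label{sec:exact}

This section is devoted to the following proposition. It says that every block subspace contains vectors on which a prescribed weight acts, while all the other large weights together have little effect.

\begin{prop}\label{exact}
For every block subspace $Y$ there is $C\ge1$ with the following property. For every $s\in\N$ there are $y\in Y\cap c_{00}$, with $\min\supp y$ arbitrarily large, and $\phi\in W_s$ such that
\[
\supp\phi\subseteq\ran y,\qquad\phi(y)=1,\qquad\|y\|\le C,
\]
and for every combination $\psi$,
\begin{equation}\label{exacteq}
|\psi^{>T}(y)-\psi^{\{s\}}(y)|\le C/m_T\qquad(1\le T<s).
\end{equation}
\end{prop}

We call $(y,\phi)$ an \emph{exact pair of weight} $s$.

\subsection{Cancellation along branches}
The first step is a James tree argument. After passing to a subsequence, a special functional takes nearly the same value on almost all pairs of consecutive vectors.

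\begin{lemma}\label{tree}
Let $(x_i)$ be a block sequence in the unit ball, and let $V_1<V_2<\cdots$ be nonempty finite intervals. There are $i_1<i_2<\cdots$ such that for every finite interval $I$ and every combination $\psi$,
\[
\Big|\sum_{l\in I}(-1)^l\psi^{V_{i_l}}(x_{i_l})\Big|\le10\sqrt{|I|}.
\]
If $\psi$ is special, the left side is at most $10$.
\end{lemma}

\begin{proof}
Special functionals along pairwise incomparable segments satisfy
\begin{equation}\label{bessel}
\sum_\nu\Phi_\nu(x)^2\le\|x\|^2 .
\end{equation}
For $i,N\in\N$, consider the first nodes of those segments in $V_i$ which carry a special functional $\Phi$ with $|\Phi(x_i)|>1/N$. By \eqref{bessel} this finite set has at most $N^2$ maximal elements in the tree order. So it is covered by paths $P_i^{N,r}$, $1\le r\le N^2$. Passing to a subsequence, assume that for all $N$ and $r$ the sets $P_i^{N,r}$ converge pointwise as $i\to\infty$. Each limit $P^{N,r}$ is a path or a branch.

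Let $b$ be one of these countably many branches, and write $t^+$ for the successor of $t$ in $b$. Let $c_i(b,j)$ be the point of $[-1,1]$ nearest to
\[
\sum_{t\in b\cap V_i}\xi_j^{t^+}(x_i).
\]
For fixed $i$ and $b$ this is zero for all large $j$. Passing to a further subsequence, assume that $\lim_ic_i(b,j)$ exists for all such $b$ and all $j$.

We choose the indices two at a time, together with integers $0=J_0<J_1<\cdots$. At step $k$ put $N_k=2^k\max V_{i_{2k-2}}$, with $N_1=2$, and let $\mathcal P_k=\{P^{N_k,r}:r\le N_k^2\}$. Take $i_{2k-1}<i_{2k}$ so large that
\begin{enumerate}
\item[(a)] every finite member of $\mathcal P_k$ lies below $V_{i_{2k-1}}$;
\item[(b)] $|c_{i_{2k}}(b,j)-c_{i_{2k-1}}(b,j)|\le1/N_k$ for all branches $b\in\mathcal P_k$ and all $j\le J_{k-1}$.
\end{enumerate}
Choose $J_k$ so that both numbers in (b) vanish for $j>J_k$. Choose $H_k>\max V_{i_{2k}}$ so that every branch in $\mathcal P_k$ has a node in $(\max V_{i_{2k}},H_k]$. All later indices $i$ are required to be so large that
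\begin{enumerate}
\item[(c)] $P_i^{N_k,r}$ and $P^{N_k,r}$ agree on $[1,H_k]$ for every $r$.
\end{enumerate}

Fix a special functional $\Phi$, with segment $\Gamma$, interval $E$ and index $j$. Put $a_l=\Phi^{V_{i_l}}(x_{i_l})\in[-1,1]$ and $\Delta_k=|a_{2k}-a_{2k-1}|$. We claim that
\begin{equation}\label{single}
\Big|\sum_{l\in I}(-1)^la_l\Big|\le8\max_{l\in I}|a_l|+\frac1{\min\Gamma}.
\end{equation}
We may assume that there is a least $k_0$ with $(a_{2k_0-1},a_{2k_0})\ne(0,0)$. Then $N_k\ge2^k\min\Gamma$ for $k>k_0$. Call $k>k_0$ \emph{quiet} if $|a_l|\le1/N_k$ for all $l>2k$.

Suppose that $k>k_0$ is not quiet, and take $l>2k$ with $|a_l|>1/N_k$. Then $E$ contains the supports of $x_{i_{2k-1}}$ and $x_{i_{2k}}$, and $\min\Gamma<V_{i_{2k-1}}$. The first node $s$ of $\Gamma\cap V_{i_l}$ lies on some path $P_{i_l}^{N_k,r}$, which therefore agrees with $\Gamma$ on $[\min\Gamma,s]$. If $P^{N_k,r}$ is finite, then (a) and (c) give $a_{2k-1}=a_{2k}=0$. Otherwise $P^{N_k,r}$ is a branch $b$. By (c), $\Gamma$ and $b$ have the same nodes in $V_{i_{2k-1}}\cup V_{i_{2k}}$, and these nodes have the same successors in $\Gamma$ and in $b$. Thus
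\[
\Delta_k=|c_{i_{2k}}(b,j)-c_{i_{2k-1}}(b,j)|.
\]
So $\Delta_k\le1/N_k$, except possibly for the one $k$ with $J_{k-1}<j\le J_k$.

If $k'<k$ are consecutive quiet indices, then $\Delta_k\le2/N_{k'}$. Leave out $k_0$, the first quiet index, and the exceptional index above. The remaining $\Delta_k$ have sum at most $2\sum_{k>k_0}1/N_k\le1/\min\Gamma$. The interval $I$ consists of pairs $\{2k-1,2k\}$ and at most two other points, so \eqref{single} follows.

This proves the assertion about special functionals. For a combination $\psi=\sum_\nu\lambda_\nu\Phi_\nu$, the numbers $\min\Gamma_\nu$ are distinct. By \eqref{single}, the Cauchy--Schwarz inequality and \eqref{bessel}, the sum in the lemma is at most
\[
8\Big(\sum_{l\in I}\sum_\nu\Phi_\nu^{V_{i_l}}(x_{i_l})^2\Big)^{1/2}+\Big(\sum_\nu\frac1{(\min\Gamma_\nu)^2}\Big)^{1/2}\le8\sqrt{|I|}+2.\qedhere
\]
\end{proof}

\subsection{Tame sequences}
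Call a block sequence $(x_i)$ in the unit ball \emph{tame} if for each $t$ we have $m_t\|x_i\|_t\le2$ for all large $i$. Call it \emph{flat} if $\lim_p\limsup_i\av{x_i}_p=0$. These are our versions of a rapidly increasing sequence and of the vanishing $\alpha$-index of \cite{AM1}.

If $(x_i)$ is not flat, then for some $c>0$ it has a subsequence with $\av{x_i}_{p_i}>c$, where $p_1=1$ and $p_i=1+\max\supp x_{i-1}$. By \eqref{lower2}, this subsequence satisfies
\begin{equation}\label{nonflat}
m_t\Big\|\sum_{i\in I}\pm x_i\Big\|_t>c|I|\qquad\text{for all signs and all sets $I$ with }1\le|I|\le n_t .
\end{equation}

\begin{lemma}\label{ris}
Let $(x_i)$ be tame. After passing to a subsequence and changing signs, there are finite intervals $V_1<V_2<\cdots$ with the following properties.

(i) $m_t\|x_i\|_t\le2$ whenever $t<V_i$.

(ii) For a finite interval $I$ put $I(t)=\{i\in I:t<V_i\}$. Then for every combination $\psi$ and every $T\ge0$,
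\[
|\psi^{>T}(x_I)|\le11\sqrt{|I|}+\sum_{t>T}\|x_{I(t)}\|_t .
\]
If $\psi$ is special, $11\sqrt{|I|}$ may be replaced by $11$.
\end{lemma}

Note that (i) gives $\|x_{I(t)}\|_t\le2|I|/m_t$.

\begin{proof}
Choose in turn $\min V_i$, the vector $x_i$, and $\max V_i$, so that (i) holds and $\sum_{t>V_i}\|x_i\|_t\le2^{-i}$. Then pass to the subsequence given by Lemma \ref{tree}, and absorb the alternating signs into the vectors. For $\chi=\psi^{>T}$ we have
\[
\chi(x_I)=\sum_{i\in I}\chi^{V_i}(x_i)+\sum_{i\in I}\sum_{t>V_i}\chi^{\{t\}}(x_i)+\sum_{t>T}\chi^{\{t\}}(x_{I(t)}).
\]
Lemma \ref{tree} bounds the first sum, and the second is at most $1$ in absolute value.
\end{proof}

\begin{lemma}\label{good}
Every block subspace $Y$ contains a tame sequence which is not flat.
\end{lemma}

\begin{proof}
\emph{Case 1: $Y$ contains no normalized flat sequence.} This is always so in $\X_1$. Take a normalized block sequence $(x_i)$ in $Y$ satisfying \eqref{nonflat}. We claim that for every $N\ge2$ there are, arbitrarily far out, vectors $z_1<\dots<z_N$ in the unit ball of $Y$ whose average $v_N$ has norm at least $1/2$. If not, induction gives $\|x_I\|\le(N/2)^a$ for all intervals $I$ of length $N^a$ beyond some fixed point. For large $t$ we have $N^{m_t}\le n_t$. Taking $a=m_t$ in \eqref{nonflat} then gives $2^{m_t}\le m_t/c$, which is false for large $t$.

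Choose the $v_N$ successive. By \eqref{upper1} and Fact \ref{count}, $m_t\|v_N\|_t\le1+n_t/N$. So $(v_N)$ is tame. Since it is seminormalized, it is not flat.

\emph{Case 2: $Y$ contains a normalized flat sequence $(x_i)$.} Then we are in $\X_0$. For fixed $k$ and $t$, flatness and \eqref{upper2} give
\begin{equation}\label{flatsum}
m_t\|x_I\|_t\le2\|x_I\|\qquad\text{for all intervals $I$ with $|I|=k$ and $\min I$ large.}
\end{equation}
In particular $(x_i)$ is tame. Flatness is preserved by subsequences and changes of sign, so we may assume that the conclusion of Lemma \ref{ris} holds as well.

It is enough to find $c>0$ with the following property: for each $p$ there are $k$ and intervals $I$ of length $k$, arbitrarily far out, such that $\av{x_I}_p\ge c\|x_I\|$. Indeed, by \eqref{flatsum} we can then choose successive vectors $v_p=x_I/\|x_I\|$ with $\av{v_p}_p\ge c$ and $m_t\|v_p\|_t\le2$ for $t\le p$.

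Let $\mu(k)$ be the upper limit of $\|x_I\|$ over intervals of length $k$ as $\min I\to\infty$. If $\mu$ is bounded, take $k=p$ and use \eqref{lower1}. Otherwise choose $k$ with $\mu(k)>100p$, and then $T$ with $\sum_{t>T}2k/m_t\le1$. Arbitrarily far out there is $I$ of length $k$ with $\|x_I\|>100p$ such that \eqref{flatsum} holds for all $t\le T$. By Lemma \ref{ris}, $|\Phi^{>T}(x_I)|\le12$ for every special $\Phi$.

Since $\|x_I\|_\infty\le1$, some combination $\psi$ has $\psi(x_I)>\frac9{10}\|x_I\|$. Write $\psi=\psi_1+\psi_2$, where $\psi_1$ collects the terms with $|\lambda_\nu|>1/p$. These coefficients satisfy $\sum|\lambda_\nu|\le p\sum\lambda_\nu^2\le p$, so
\[
|\psi_1(x_I)|\le\sum_{t\le T}\|x_I\|_t+12p\le\Big(\frac2{15}+\frac{12}{100}\Big)\|x_I\|.
\]
As $\psi_2\in D_p$, we get $\av{x_I}_p\ge\frac12\|x_I\|$.
\end{proof}

\subsection{Proof of Proposition \ref{exact}}
By Lemma \ref{good}, $Y$ contains a tame sequence $(x_i)$ which satisfies \eqref{nonflat} for some $0<c<1$ and the conclusion of Lemma \ref{ris}. Fix $s$, define $\theta\in(\frac12,1)$ by $(3n_{s-1})^{1-\theta}=2$, and put
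\[
h(N)=N^\theta+N/m_s .
\]
Let $A\ge2$ be the least number such that $\|x_I\|\le Ah(|I|)$ for all finite intervals $I$. It is finite because $\|x_I\|\le|I|$.

We first show that
\begin{equation}\label{low}
m_t\|x_{I(t)}\|_t\le2Ah(|I|)\qquad(t<s).
\end{equation}
Let $\phi=m_t^{-1}\sum_r\alpha_r\in W_t$, with associated integers $p_1<\dots<p_{n_t+1}$. At most $n_t+1$ of the vectors $x_i$, $i\in I(t)$, satisfy $\min\supp x_i<p_r\le\max\supp x_i$ for some $r$. For each of these, $m_t|\phi(x_i)|\le2\le Ah(1)$. The indices $i\in I(t)$ with $\supp x_i\subseteq[p_r,p_{r+1})$ form an interval $I_r$, and $|\alpha_r(x_{I_r})|\le Ah(|I_r|)$. On the remaining vectors $\phi$ vanishes. We have used at most $2n_t+1\le3n_{s-1}$ disjoint subsets of $I$, so \eqref{low} follows from the concavity of $N^\theta$ and the choice of $\theta$.

Since $\|x_I\|_\infty\le1$, Lemma \ref{ris} and \eqref{low} now give
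\[
\|x_I\|\le11\sqrt{|I|}+\frac2{15}Ah(|I|)+\frac{4|I|}{m_s}\le\Big(11+\frac2{15}A\Big)h(|I|).
\]
Hence $A\le13$.

Take an interval $I$ of length $n_s$ so far out that $I(s)=I$, and put $z=(m_s/n_s)x_I$. We have $n_s^{1-\theta}\ge2^{m_s}\ge m_s$, so $h(n_s)\le2n_s/m_s$. Thus $\|z\|\le26$, and $\|z\|_t\le52/m_t$ for $t<s$. Also $\sqrt{n_s}\ge m_s^2$, so Lemma \ref{ris} gives
\[
|\psi^{>s}(z)|\le\frac{11m_s}{\sqrt{n_s}}+\frac{4m_s}{m_{s+1}}\le\frac{15}{m_s}.
\]
For $1\le T<s$ it follows that
\[
|\psi^{>T}(z)-\psi^{\{s\}}(z)|\le\frac{104}{m_{T+1}}+\frac{15}{m_s}\le\frac{26}{m_T}.
\]
By \eqref{nonflat} there is $\phi\in W_s$ with $\phi(z)>c$, and we may restrict it to $\ran z$. Put $y=z/\phi(z)$ and $C=26/c$.\qed

\section{Coarse universality of all subspaces}\label{sec:main}

We can now state the main results precisely.

\begin{theorem}\label{main}
Let $Y$ be a subspace of the separable dual space $(\X_0,\tn\cdot)$, and let $\ep>0$. There are an operator $Q:Y\to c_0$ of norm at most $1$ and a uniformly continuous $F:c_0\to Y$ such that $QF(x)=x$ and
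\[
\|x-y\|\le\tn{F(x)-F(y)}\le(2+\ep)\|x-y\| .
\]
The first inequality holds for all $x,y$, and the second whenever $\|x-y\|\ge\ep$.
\end{theorem}

\begin{theorem}\label{main2}
Every separable metric space embeds into every subspace of the separable dual space $\X_1$ by a map which is both a coarse and a uniform embedding. Given $\kappa:\N\to[16,\infty)$ tending to infinity, $(n_t)$ can be chosen so that
\[
\Big\|\sum_{i=1}^kx_i\Big\|\ge\frac1{\kappa(k)}\sum_{i=1}^k\|x_i\|\qquad\text{for all }x_1<\dots<x_k\text{ in }\X_1 .
\]
\end{theorem}

Both follow from Theorem \ref{embed} and the next proposition.

\begin{prop}\label{system}
Let $X$ be $\X_1$ or $(\X_0,\tn\cdot)$, and let $Y$ be a block subspace. There is a lifting system $Q,(S_d)$ in $X$ such that every $S_d$ takes values in $Y$. In $\X_1$ it satisfies $\Lambda(k)/k\to0$. In $(\X_0,\tn\cdot)$ it satisfies $\Lambda(k)\le1$ for all $k$.
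\end{prop}

\subsection{A branch which maps onto $c_0$}
Let $C$ be the constant of Proposition \ref{exact} for $Y$. We build a branch $b=\{t_1<t_2<\cdots\}$, starting with $t_1=1$. Given $t_l$, choose exact pairs $(y_{l,j},\phi_{l,j})$, $1\le j\le l$, of weight $t_l$, with $y_{l,1}<\dots<y_{l,l}$ coming after all the vectors chosen earlier. Put $\phi_{l,j}=0$ for $j>l$, and let $t_{l+1}$ be a node with parent $t_l$ and list $(\phi_{l,j})_j$. Note that $t_l\ge l$ and $\min\supp y_{l,1}\ge l$.

For $x\in c_{00}$ and $w\in\ell_\infty^l$ define
\[
Qx=\Big(\sum_l\phi_{l,j}(x)\Big)_{j\in\N},\qquad R_lw=\sum_{j=1}^lw(j)y_{l,j}.
\]
The vector $Qx$ is finitely supported, and each of its coordinates is the value of a special functional at $x$. So $Q$ extends to an operator $X\to c_0$ of norm at most $1$. Clearly $QR_lw=w$.

For a combination $\psi$, define a linear functional $\psi_b$ on the linear span of the $y_{l,j}$ by
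\[
\psi_b\Big(\sum_lR_lw_l\Big)=\sum_l\psi^{\{t_l\}}(R_lw_l).
\]
By \eqref{exacteq},
\begin{equation}\label{offdiag}
|\psi^{>T}(R_lw)-\psi_b(R_lw)|\le C\|w\|_{\ell_1}/m_T\qquad(1\le T<l).
\end{equation}
At most one of the segments of $\psi$ meets $b$, because they are incomparable. Let $\lambda(\psi)$ be the absolute value of its coefficient, or $0$ if there is no such segment.

\begin{lemma}\label{diag}
For every finite sum $x=\sum_lR_lw_l$ and every combination $\psi$,
\[
|\psi_b(x)|\le\lambda(\psi)\Big(\Sigma(w_l)+3C\max_l\|w_l\|_{\ell_1}\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $\psi$ is a special functional whose segment $\Gamma$ meets $b$. Let $E$ and $j$ be its interval and index. We have $\Gamma\cap b=\{t_l:l_1\le l\le l_2\}$ for some $l_1\le l_2$. For $l_1\le l<l_2$ the term of weight $t_l$ is $\pm E\phi_{l,j}$, with a sign independent of $l$.

Those $l\in[l_1,l_2)$ for which $E$ contains the supports of all of $y_{l,1},\dots,y_{l,l}$ form an interval $L$. Together they contribute $\pm\sum_{l\in L}w_l(j)$. The only other contributions come from $l_2$ and from at most two indices $l$ at the ends of $E$. Each of these is at most $\|R_lw_l\|\le C\|w_l\|_{\ell_1}$.
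\end{proof}

\subsection{Averaging along the branch}
So far we only know that $R_l$ has norm at most $Cd$ on $\ell_\infty^d$. Averaging removes the dependence on both $C$ and $d$.

\begin{lemma}\label{average}
There are integers $T_d\ge d$ and finite intervals $L_1<L_2<\cdots$, with $L_d>T_d$ and $|L_d|\ge3Cd^2$, such that the operators
\[
S_d=\frac1{|L_d|}\sum_{l\in L_d}R_l:\ell_\infty^d\to Y
\]
have the following properties for $\|u\|\le1$.

(i) $|S_du|_{n_{T_d}}\le2$. In particular $\|S_du\|\le2$, and $\|S_du\|_t\le2/m_t$ for $t\le T_d$.

(ii) $|\psi^{>T}(S_du)-\psi_b(S_du)|\le2/m_T$ for every combination $\psi$ and $1\le T\le d$.
\end{lemma}

\begin{proof}
Fix $d$. Choose $T_d\ge d$ with $Cd/m_{T_d}\le1/m_d$, and put $n=n_{T_d}$. Let $g(N)$ be the supremum of $\|\sum_{l\in L}R_lu\|$ over $u$ in the unit ball of $\ell_\infty^d$ and intervals $L>T_d$ with $|L|\le N$. Then $g(N)\le CdN$.

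Such a sum has supremum norm at most $C$. To estimate a combination on it, use \eqref{offdiag} and Lemma \ref{diag} for the weights above $T_d$. For the other weights use \eqref{upper1} and Fact \ref{count}. This gives
\[
g(N)\le\Big(1+\frac1{m_d}\Big)N+3Cd+\frac1{15}g^{[n]}(N).
\]
By Fact \ref{count}, $\gamma(g)\le\frac{17}{16}+\frac1{15}\gamma(g)$, and so $\gamma(g^{[n]})\le\gamma(g)<2$. Therefore (i) holds for every sufficiently long interval $L_d>T_d$.

By (i) and \eqref{offdiag}, the left side of (ii) is at most
\[
\sum_{T<t\le T_d}\frac2{m_t}+\frac1{m_d}\le\frac4{m_{T+1}}+\frac1{m_T}\le\frac2{m_T}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{system}]
The operators $Q$ and $S_d$ form a lifting system, and it remains to estimate its growth function. Let
\[
x=\sum_{i=1}^kS_{d_i}u_i,\qquad d\le d_1<\dots<d_k,\qquad\Sigma(u_i)\le1 .
\]
Then $x=\sum_lR_lw_l$, where $w_l=u_i/|L_{d_i}|$ for $l\in L_{d_i}$ and $w_l=0$ otherwise. Each interval sum of $(w_l)$ is a convex combination of $0$ and interval sums of $(u_i)$, so $\Sigma(w_l)\le1$. Also $3C\|w_l\|_{\ell_1}\le1/d$, and in particular $\|x\|_\infty\le1$. Apply Lemmas \ref{diag} and \ref{average} to the combination $\psi^{>T}$. We obtain
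\begin{equation}\label{key}
|\psi^{>T}(x)|\le\lambda(\psi^{>T})\Big(1+\frac1d\Big)+\frac{2k}{m_T}\qquad(1\le T\le d).
\end{equation}

\emph{The space $\X_1$.} By \eqref{key} and \eqref{upper1},
\[
\|x\|\le2+\frac{2k}{m_T}+\frac1{15}|x|_{n_T}.
\]
A sum of consecutive terms of $x$ has the same form as $x$. Using Fact \ref{count} and letting $d\to\infty$, we get
\[
\Lambda(k)\le2+\frac{2k}{m_T}+\frac1{15}\Lambda^{[n_T]}(k).
\]
Hence $\gamma(\Lambda)\le2/m_T+\gamma(\Lambda)/15$ for every $T$. Since $\gamma(\Lambda)\le2$, it follows that $\gamma(\Lambda)=0$.

\emph{The space $\X_0$.} We first claim that $\av x_d\le5k/d$. Let $\alpha\in D_d$ be an average of $q\ge d$ functionals. The average of $q$ numbers is at most the average of the $d$ largest, so Lemma \ref{average}(i) gives $|\alpha(S_{d_i}u_i)|\le2/d$ for each $i$. If instead $\alpha$ is a combination with coefficients at most $1/d$, then Lemma \ref{average}(i) and \eqref{key} with $T=d$ give
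\[
|\alpha(x)|\le\frac1d\sum_{t\le d}\frac{2k}{m_t}+\frac2d+\frac{2k}{m_d}\le\frac{5k}d .
\]
This proves the claim.

Now fix $k$ and $0<\delta<1/4$. Choose $T$ with $2k/m_T\le\delta$, and let $d\ge5kn_T/\delta$. As $d\le\min\supp x$, the claim and \eqref{upper2} give
\begin{equation}\label{small}
\sum_{t\le T}\|x\|_t\le\frac{\|x\|+\delta}{15}.
\end{equation}
Together with \eqref{key} this yields $\|x\|\le1+2\delta+(\|x\|+\delta)/15$, and so $\|x\|\le2$.

Finally let $\Phi$ be special. If its segment does not meet $b$ above $T$, then \eqref{key} and \eqref{small} give $|\Phi(x)|\le\delta+(2+\delta)/15\le1$. If it does, then its nodes up to $T$, and their successors in the segment, all lie on $b$. The terms of weight at most $T$ are then of the form $\pm E\phi_{l,j}$ with $l\le T\le d$, and they vanish on $x$. So $|\Phi(x)|\le1+2\delta$ by \eqref{key}. Thus $\tn x\le1+2\delta$ for all large $d$, and $\Lambda(k)\le1$.
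\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{main2}}
Let $X$ be either space, let $Y$ be any subspace, and let $\eta>0$. By the usual gliding hump and small perturbation argument, there are a block subspace $Z$ and an automorphism $A$ of $X$ with $A(Z)\subseteq Y$ and $\|A\|,\|A^{-1}\|\le1+\eta$. Let $Q,(S_d)$ be given by Proposition \ref{system} for $Z$. Then
\[
(1+\eta)^{-1}QA^{-1}|_Y\qquad\text{and}\qquad(1+\eta)AS_d
\]
form a lifting system in $Y$ with growth function at most $(1+\eta)^2\Lambda$.

For small $\eta$, Theorem \ref{embed}(i) now gives Theorem \ref{main}. The lower estimate holds because $F$ is a right inverse of an operator of norm at most $1$. Theorem \ref{embed}(ii) and Aharoni's theorem give the first assertion of Theorem \ref{main2}.

For the second assertion, choose each $n_t$, $t\ge1$, so large that $\kappa(k)\ge m_{t+1}$ for $k>n_t$. If $t\ge1$ is least with $k\le n_t$, then $m_t\le\kappa(k)$. In $\X_1$ we have $\av x_p=\|x\|$, so the estimate follows from \eqref{lower2}.\qed

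\begin{corollary}\label{cor}
There is a hereditarily indecomposable separable dual space $X$ such that, for every subspace $Y$ of $X$:

(i) every separable metric space embeds into $Y$ by a map which is both a coarse Lipschitz and a uniform embedding;

(ii) $Y$ is uniformly homeomorphic to $Y\oplus c_0$.
\end{corollary}

\begin{proof}
Every subspace $Y$ of $\X_0$ satisfies (i), by Theorem \ref{main} and Aharoni's theorem. The map $y\mapsto(y-F(Qy),Qy)$ is a uniform homeomorphism from $Y$ onto $\ker Q\oplus c_0$, with inverse $(z,x)\mapsto z+F(x)$. Since $c_0$ is isomorphic to $c_0\oplus c_0$, (ii) follows.

Reflexive spaces are not coarsely universal \cite{K2}. Neither is $\ell_1$, as it coarsely embeds into $\ell_2$. By Lemma \ref{bc}, $\X_0$ does not contain $c_0$. A space with an unconditional basis is reflexive or contains $c_0$ or $\ell_1$, by James' theorem, so $\X_0$ has no unconditional basic sequence. By Gowers' dichotomy \cite{G2} it has a hereditarily indecomposable subspace, which after a perturbation we may take to be a block subspace $X$. The basis of $X$ is monotone and boundedly complete, so $X$ is a dual space.
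\end{proof}

\begin{remark}
The predual of $\X_1$ has Szlenk index $\omega$. Indeed, suppose that the $\ep$-Szlenk derivative of order $n_t$ of the unit ball of $\X_1$ is nonempty. A gliding hump argument gives a vector in the ball with $n_t$ successive pieces of norm at least $\ep/4$. By \eqref{lower2}, $n_t\ep/4\le m_t$, which fails for large $t$. By \cite[Theorem 4.3]{BLPP}, therefore, $c_0$ has no coarse Lipschitz embedding into $\X_1$, although it embeds coarsely into all its subspaces.
\end{remark}

\section{Further questions}

There is a separable space without $c_0$ which contains a bi-Lipschitz copy of every separable metric space \cite{O}. Such a space cannot be a dual, but the hereditary question still makes sense.

\begin{Question}
If $c_0$ has a bi-Lipschitz embedding into every subspace of $X$, must $X$ contain $c_0$ linearly?
\end{Question}

A coarsely universal space can have finite cotype \cite{FC}. The space $\X_0$ does not, since $(S_{d+1}e_1-S_de_1)$, with $d$ odd, generates a $c_0$ spreading model.

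\begin{Question}
Is there a Banach space of finite cotype all of whose subspaces are coarsely universal?
\end{Question}

\begin{thebibliography}{BLPP}

\bibitem[A]{A} I. Aharoni, \emph{Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$}, Israel J. Math. 19 (1974), 284--291.

\bibitem[AAT]{AAT} S. A. Argyros, A. D. Arvanitakis and A. G. Tolias, \emph{Saturated extensions, the attractors method and hereditarily James tree spaces}, arXiv:0807.2392.

\bibitem[AM1]{AM1} S. A. Argyros and P. Motakis, \emph{A reflexive HI space with the hereditary invariant subspace property}, arXiv:1111.3603.

\bibitem[AM2]{AM2} S. A. Argyros and P. Motakis, \emph{A dual method of constructing hereditarily indecomposable Banach spaces}, Positivity 20 (2016); arXiv:1504.01564.

\bibitem[BLPP]{BLPP} B. M. Braga, G. Lancien, C. Petitjean and A. Proch\'azka, \emph{On Kalton's interlaced graphs and nonlinear embeddings into dual Banach spaces}, arXiv:1909.12132.

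\bibitem[FC]{FC} \emph{A coarsely and uniformly universal Banach space with finite cotype}, preprint (2026), arXiv:2612.09743.

\bibitem[G1]{G1} W. T. Gowers, \emph{A Banach space not containing $c_0$, $\ell_1$ or a reflexive subspace}, Trans. Amer. Math. Soc. 344 (1994), 407--420.

\bibitem[G2]{G2} W. T. Gowers, \emph{A new dichotomy for Banach spaces}, Geom. Funct. Anal. 6 (1996), 1083--1093.

\bibitem[GM]{GM} W. T. Gowers and B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. 6 (1993), 851--874.

\bibitem[JKS]{JKS} S. Jackson, C. Krause and B. Sar\i, \emph{On coarse geometry of separable dual Banach spaces}, arXiv:2501.01561.

\bibitem[K1]{K1} N. J. Kalton, \emph{Spaces of Lipschitz and H\"older functions and their applications}, Collect. Math. 55 (2004), 171--217.

\bibitem[K2]{K2} N. J. Kalton, \emph{Coarse and uniform embeddings into reflexive spaces}, Q. J. Math. 58 (2007), 393--414.

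\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach Spaces I}, Springer, 1977.

\bibitem[MR]{MR} B. Maurey and H. P. Rosenthal, \emph{Normalized weakly null sequence with no unconditional subsequence}, Studia Math. 61 (1977), 77--98.

\bibitem[OS]{OS} E. Odell and Th. Schlumprecht, \emph{On the richness of the set of $p$'s in Krivine's theorem}, Oper. Theory Adv. Appl. 77 (1995), 177--198.

\bibitem[O]{O} OpenAI, \emph{Bi-Lipschitz absorption of $c_0$ without a linear copy of $c_0$}, preprint (2026), github.com/openai/math.

\bibitem[Sa]{Sa} B. Sar\i, \emph{A coarse-Lipschitz embedding of $c_0$ into a separable dual Banach space}, arXiv:2608.04117.

\bibitem[Sch]{Sch} Th. Schlumprecht, \emph{An arbitrarily distortable Banach space}, Israel J. Math. 76 (1991), 81--95.

\end{thebibliography}

\end{document}
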